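\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,enumitem,hyperref}
\setlist[enumerate]{label=\emph{(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\nt}[1]{\|#1\|_{L^2}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial_\tau}

\begin{document}
\title[Multi-solitary waves for the 3D energy-critical NLS]
{Existence of multi-solitary waves for the three-dimensional
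energy-critical Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing energy-critical Schr\"odinger equation
\[
i\partial_tu+\Delta u+|u|^4u=0,\qquad (t,x)\in\R\times\R^3 .
\]
Its ground state $W$ is not square integrable, so that the Galilean boosts of
$W$ have infinite energy. We show that multi-solitary waves exist nevertheless.
For any number of distinct velocities $v_k$, and any translations $x_k$, phases
$\gamma_k$ and constants $\ell_k>0$, we construct a Schwartz solution such that,
in $\dot H^1$ as $t\to+\infty$,
\[
u(t)=\sum_k e^{i(\gamma_k+|v_k|^2t/4)}\Big(\frac t{\ell_k}\Big)^{1/2}
W\Big(\frac t{\ell_k}(\cdot-x_k-v_kt)\Big)+e^{it\Delta}u_++o(1).
\]
The radiation $u_+$ can be taken in any given open subset of $H^1$. Earlier
constructions for this equation involve a single bubble.
\end{abstract}
\maketitle

\section{Introduction}

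\subsection{Problem Setup}
This paper concerns the equation
\begin{equation}\label{nls}
i\partial_tu+\Delta u+f(u)=0,\qquad f(u)=|u|^4u,\qquad (t,x)\in\R\times\R^3 .
\end{equation}
It is locally well-posed in $\dot H^1$ and in $H^1$ by \cite{CW}. The flow
preserves the energy $\frac12\int|\nabla u|^2-\frac16\int|u|^6$ and, when it is
finite, the mass $\int|u|^2$. The ground state
\[
W(x)=\big(1+\tfrac13|x|^2\big)^{-1/2},\qquad \Delta W+W^5=0,
\]
gives the threshold for scattering \cite{KM}. According to the soliton
resolution picture, a bounded global solution above this threshold should
typically split into a free wave and finitely many decoupled solitary waves. We
address the converse question: do solutions of \eqref{nls} containing several
solitary waves exist?

For subcritical equations one starts from a sum of Galilean boosts of the ground
state. This is impossible here. Indeed $W\sim\sqrt3/|x|$ is not in $L^2$, so
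$e^{iv\cdot x/2}W\notin\dot H^1$ for every $v\ne0$.

\subsection{Statement of the Main Result}

\begin{theorem}\label{main}
Let $K\ge1$ and let $v_1,\dots,v_K\in\R^3$ be distinct. Let $x_k\in\R^3$,
$\gamma_k\in\R$, $\ell_k>0$, and set
\[
W_k(t,x)=e^{i(\gamma_k+|v_k|^2t/4)}\Big(\frac t{\ell_k}\Big)^{1/2}
W\Big(\frac t{\ell_k}(x-x_k-v_kt)\Big).
\]
Let $\mathcal O$ be a nonempty open subset of $H^1(\R^3)$. There exist $T_0>0$,
$u_+\in\mathcal O$ and a solution $u\in C([T_0,\infty);\mathcal S(\R^3))$ of
\eqref{nls} such that, as $t\to+\infty$,
\begin{equation}\label{conv}
\Big\|u(t)-e^{it\Delta}u_+-\sum_{k=1}^KW_k(t)\Big\|_{\dot H^1}
+\nt{u(t)-e^{it\Delta}u_+}\longrightarrow0 .
\end{equation}
\end{theorem}

\begin{remark}
Multi-solitary waves of energy-subcritical Schr\"odinger equations were
constructed by Merle \cite{Me}, Martel and Merle \cite{MM06}, and C\^ote, Martel
and Merle \cite{CMM}. For the energy-critical wave equation, whose Lorentz
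boosts do preserve the energy space, they are due to Martel and Merle
\cite{MM16,MM25} in dimension five and to Kadar \cite{Ka} in dimension three.
For the energy-critical Schr\"odinger equation, radial solutions with two
concentric bubbles were obtained by Jendrej \cite{Je} in dimensions at least
seven, and by Jendrej, Li and Xu \cite{JLX} in dimension six.

For \eqref{nls} itself, Ortoleva and Perelman \cite{OP} found radial global
solutions with one bubble of width $t^{-\nu}$, for small $|\nu|$. Radial finite
time blow-up with one bubble is due to Schmid \cite{Sc} and, for smooth data, to
Kim \cite{Ki}. Chung and Han \cite{CH} constructed a solution that follows one
sign-changing stationary state of oscillating shape. We know of no earlier
solution of \eqref{nls} that resolves into two or more solitary waves.
Theorem~\ref{main} needs no symmetry, no smallness of the radiation, and no
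condition on the velocities other than that they be distinct.
\end{remark}

\begin{remark}
Concentration cannot be avoided at finite mass. If
$\lambda_n^{1/2}u(t_n,y_n+\lambda_n\cdot)\rightharpoonup W$ in $\dot H^1$, then
the $L^2$ norms $\lambda_n^{-1}\nt u$ of these functions tend to infinity, so
$\lambda_n\to0$. The width $1/t$ also occurs for the critical heat equation in
$\R^3$ with rapidly decaying data \cite{dPMW}. By \eqref{conv}, all the mass
ends up in the radiation, which can therefore be arbitrarily small but is not
zero. We make no claim about uniqueness or stability.
\end{remark}

\subsection{Notation}
We write $\ip gh=\operatorname{Re}\int g\bar h$ and
$f'(u)h=3|u|^4h+2|u|^2u^2\bar h$. The operator $f'(u)$ is real-linear and
symmetric. Linear always means real-linear. The ball of radius $R$ centered at
the origin is $B_R$. We fix a smooth radial cutoff $0\le\chi\le1$, equal to $1$
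on $B_1$ and to $0$ outside $B_2$, and put $\chi_R=\chi(\cdot/R)$. The symbol
$O(\tau^\infty)$ means $O(\tau^n)$ for every $n$ as $\tau\to0^+$.

\subsection{Ground state and spectral theory}
Let $\Lambda=\frac12+x\cdot\nabla$ and $\cH=-\Delta-f'(W)$. Thus $\cH$ acts as
$L_+=-\Delta-5W^4$ on real parts and as $L_-=-\Delta-W^4$ on imaginary parts.

\begin{lemma}\label{spec}
\begin{enumerate}
\item \emph{Spectral properties.} The form $\ip{\cH h}h$ on $\dot H^1$ has Morse
index one, and its kernel is spanned by $iW$, $\Lambda W$ and the $\partial_jW$.
There are $e_0>0$ and nonzero radial Schwartz functions $\cY^\pm$ with
$-i\cH\cY^\pm=\pm e_0\cY^\pm$.
\item \emph{Coercivity.} We have $\ip{\cH\cY^+}{\cY^-}\ne0$. For every large $M$
there is $\kappa\in(0,1)$ such that, for all $h\in\dot H^1$,
\[
\ip{\cH h}h\ge\kappa\nt{\nabla h}^2-\kappa^{-1}\sum_{g}\ip hg^2,
\]
where $g$ runs over $\cH\cY^\pm$, $\chi_MW$, $i\chi_M\Lambda W$ and the
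$\chi\partial_jW$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is known: see \cite{BE} for $L_+$, note that $L_-W=0$ with $W>0$, and
see \cite[Lemma 5.1]{DM} for $\cY^\pm$.

The eigenvalue equation gives $\ip{\cH\cY^\pm}{\cY^\pm}=0$, and the plane spanned
by $\cY^\pm$ meets the kernel only at $0$. A form of index one cannot vanish
identically on such a plane. Hence $\ip{\cH\cY^+}{\cY^-}\neq0$, and the plane
contains a negative direction. On its $\cH$-orthogonal complement the form is
therefore nonnegative, and it vanishes only on the kernel. Since
$\int\chi_MW\Lambda W\to-\infty$, no nonzero element of the kernel is orthogonal
to all the listed functions when $M$ is large. The inequality follows by
contradiction, as $\ip{f'(W)h}h$ is weakly continuous on $\dot H^1$.
\end{proof}

\subsection{Outline of the paper}
In Section~\ref{s2} we pass to pseudo-conformal variables, in which distinct
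velocities become distinct points, as in the mass-critical case \cite{Me}. We
then build compactly supported bubbles that solve the equation to infinite order.
The alternation of an elliptic and a dispersive step goes back to
\cite{KST,OP}. The use of an ansatz of arbitrary order to compensate for losses
in the linear theory appears in \cite{Ka}.

Section~\ref{s3} shows that the linearized equation loses only a fixed power of
time. As in \cite{MM06}, the energy is corrected by localized momenta and masses.
The main difficulty comes from the resonances $iW,\Lambda W\notin L^2$. We
measure them by functionals depending on a radius; such functionals are also used
in \cite{CH}. They yield a H\"older estimate in time, and the one term of the
energy identity that is too large pointwise is then integrated by a dyadic
argument in the manner of Young \cite{Yo}. Section~\ref{s4} concludes by the
compactness scheme of \cite{Me,MM06,CMM}.

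\section{Dynamics of $K$ solitary waves}\label{s2}

\subsection{Pseudo-conformal variables}
Put $\tau=1/t$, $y=x/t$ and
\[
(\cT\psi)(t,x)=t^{-3/2}e^{i|x|^2/4t}\,\overline{\psi(\tau,y)} .
\]
At each time $\cT$ is an isometry of $L^2$. It maps free waves to free waves, and
$u=\cT\psi$ solves \eqref{nls} if and only if
\begin{equation}\label{conf}
\cR(\psi):=i\pt\psi+\Delta\psi+\tau^4f(\psi)=0 .
\end{equation}
With $b_k=x_k/2$, the map $\cR$ commutes with the Galilean transforms
\[
(\cG_kh)(\tau,y)=e^{i(b_k\cdot(y-v_k)-|b_k|^2\tau)}\,h(\tau,y-v_k-2b_k\tau).
\]
For $z\in\R^3$, $r=|z|$ and $c\in\CC\setminus\{0\}$, let
$\Sigma_c=(r^2+\tau^4|c|^4/3)^{1/2}$ and
\begin{equation}\label{Qc}
Q_c(\tau,z)=\frac c{\Sigma_c}
=\frac c{\tau|c|}\,\lambda^{-1/2}W\Big(\frac z\lambda\Big),
\qquad\lambda=\frac{\tau^2|c|^2}3 .
\end{equation}
Then $\Delta Q_c+\tau^4f(Q_c)=0$. Set
$c_k^0=\sqrt{3\ell_k}\,e^{i(v_k\cdot x_k/2-\gamma_k)}$ and $X=x-x_k-v_kt$. A
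direct computation gives
\begin{equation}\label{back}
\cT\cG_k(\tau\nabla Q_{c_k^0})=e^{i(|X|^2/4t+v_k\cdot X/2)}\,\nabla W_k .
\end{equation}

\subsection{Two linear problems}
We use the weights
\[
\rho=(\tau+r^2)^{1/2},\qquad \sigma=(\tau^4+r^2)^{1/2},\qquad
\rho^4\lesssim\sigma\le\rho\quad(\rho\le1).
\]
Consider smooth functions $g(\tau,z)$, radial in $z$, defined for $\tau>0$ and
$\rho$ small. We write
\begin{align*}
g\in Y^{m,q}&\quad\text{if}\quad
|\pt^j\partial_z^\alpha g|\lesssim_{j,\alpha}\rho^{m-2j}\sigma^{q-|\alpha|}
\quad\text{for all }j,\alpha,\\
g\in S^m&\quad\text{if}\quad
|\pt^j\partial_z^\alpha g|\lesssim_{j,\alpha}\rho^{m-2j-|\alpha|}
\quad\text{for all }j,\alpha .
\end{align*}
Such functions extend smoothly to $\{\tau=0,\ z\neq0\}$. We identify smooth
radial functions with smooth even functions of $r\in\R$. The operators
$\partial_r^2$ and $r^{-1}\partial_r$ map $S^m$ to $S^{m-2}$. Exponents add under
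products, $S^m\subset Y^{m,0}$, and
\begin{equation}\label{incl}
Y^{m,q}\subset Y^{m+s,q-s}\cap Y^{m-4s,q+s}\qquad(s\ge0).
\end{equation}
In particular $\tau^4\in Y^{8,0}\subset Y^{0,2}$, so $\sigma^q\in Y^{0,q}$. We
also put
\[
Y_\infty^{m,q}=\bigcap_{s\ge0}Y^{m-s,q+s}\subset S^{m+q}.
\]

Borel summation is available in two forms. If $g_n\in Y^{m-2n,q+2n}$ on a common
domain and $\epsilon_n\to0$ fast enough, then
$g=\sum\chi(\sigma/(\epsilon_n\rho))g_n$ satisfies
$g-\sum_{n<N}g_n\in Y^{m-2N,q+2N}$ for every $N$. The same holds for sequences in
$Y^{m+2n,q}$ or in $S^{m+2n}$, with the cutoffs $\chi(\rho/\epsilon_n)$.

Fix $c^0\ne0$ and let $\mathcal L=\Delta+\tau^4f'(Q_{c^0})$.

\begin{lemma}\label{inner}
For $G\in Y^{m,-7/4}$ there is $\phi\in Y^{m,1/4}$ such that
$(i\pt+\mathcal L)\phi+G\in Y_\infty^{m,-7/4}$.
\end{lemma}

\begin{proof}
We first work in the region $r\le2\sqrt\tau$, where $\rho\simeq\sqrt\tau$. In the
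variable $x=z/\lambda$, after a constant rotation of the phase, $\mathcal L$
becomes $-\lambda^{-2}\cH$. The radial equation $L_\pm h=0$ has a smooth solution
$h=O(\langle x\rangle^{-1})$, namely $\Lambda W$ or $W$. It has a second solution
$\Gamma=O(1+|x|^{-1})$ with $s^2(h\Gamma'-h'\Gamma)(s)=1$. For a smooth radial
$g$, the function
\[
h(|x|)\int_0^{|x|}\Gamma g\,s^2\,ds-\Gamma(|x|)\int_0^{|x|}hg\,s^2\,ds
\]
is a smooth solution of $L_\pm\phi=g$. It is $O(\langle x\rangle^q)$ if
$g=O(\langle x\rangle^{q-2})$ and $q>0$. Its derivatives are estimated by this
formula and the equation for $|x|\ge1$, and by elliptic regularity near $0$. The
formula commutes with $\tau\pt$ at fixed $x$, which is $\tau\pt+2z\cdot\nabla$. We
thus have a right inverse $\mathcal L^{-1}:Y^{m,q-2}\to Y^{m,q}$ in this region,
for all $m$ and all $q>0$.

Define $\phi_0=-\mathcal L^{-1}G$ and
$\phi_{n+1}=-\mathcal L^{-1}(i\pt\phi_n)$. Then $\phi_n\in Y^{m-2n,1/4+2n}$, and a
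Borel sum of the $\phi_n$ has the required property for $r\le2\sqrt\tau$.
Multiply it by $\chi_{\sqrt\tau}$. The additional errors belong to $Y^{m,-7/4}$
and are supported where $\sigma\simeq\rho$, so they belong to
$Y_\infty^{m,-7/4}$.
\end{proof}

\begin{lemma}\label{outer}
Let $m>0$ be a non-integer. For $G\in S^{m-2}$ there is $B\in S^m$ such that
$(i\pt+\partial_r^2)B=G$ for $\rho$ small.
\end{lemma}

\begin{proof}
A dyadic partition of unity gives
$G=\sum_n2^{-n(m-2)}G_n(4^n\tau,2^nr)$ for $\rho$ small. Here the $G_n$ are even
in $r$, supported in $\frac12\le\rho\le2$, and bounded in
$C^\infty(\{\tau\ge0\})$. The functions
\[
B_n(\tau)=i\int_\tau^\infty e^{i(\tau-s)\partial_r^2}G_n(s)\,ds
\]
solve $(i\pt+\partial_r^2)B_n=G_n$. They are even, vanish for $\tau\ge4$, and are
Schwartz in $r$ together with their time derivatives, uniformly in $n$.

Let $P_n$ be the part of the Taylor series of $B_n$ at $(0,0)$ formed by the
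monomials $\tau^jr^l$ with $2j+l<m$. Since $G_n$ vanishes near $(0,0)$, we have
$(i\pt+\partial_r^2)P_n=0$. With $d=2j+l$,
\[
|\pt^j\partial_r^l(B_n-P_n)|\lesssim
\begin{cases}\rho^{\max(\lceil m\rceil-d,0)},&\rho\le1,\\
\rho^{\lfloor m\rfloor-d},&\rho\ge1.\end{cases}
\]
Set $B=\sum_n2^{-nm}(B_n-P_n)(4^n\tau,2^nr)$. Summing geometric series over
$2^n\rho\le1$ and over $2^n\rho>1$ gives
$|\pt^j\partial_r^lB|\lesssim\rho^{m-d}$.
\end{proof}

\subsection{The approximate solution}

\begin{proposition}\label{app}
Let $c^0\ne0$. For every small $\delta>0$ there are smooth functions $c(\tau)$ and
$\Psi(\tau,z)$, defined for small $\tau>0$, with $\Psi$ radial and supported in
$\overline{B_\delta}$, such that the following hold.
\begin{enumerate}
\item $\cR(\Psi)$ and all its derivatives are $O(\tau^\infty)$, uniformly in $z$.
\item $|c-c^0|+\tau|\dot c|+\tau^2|\ddot c|\lesssim\tau^{9/8}$,
$\ |\pt^j\partial_z^\alpha\Psi|\lesssim\tau^{-j}\sigma^{-1-|\alpha|}$, and
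$\nt{\pt\Psi}\lesssim1$.
\item On $B_{3\delta}$, the difference $h=\Psi-Q_{c(\tau)}$ satisfies
$|h|+\tau|\pt h|+\sigma|\nabla h|\lesssim\rho\sigma^{1/4}$.
\item $\Psi(\tau)\to\Psi^*$ in $L^2$ as $\tau\to0$, and $|\Psi^*|\le C/r$ with $C$
independent of $\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1.} The ansatz. We look for $\psi=Q_A+w$, where the parameter $c$ in
\eqref{Qc} is replaced by a function $A(\tau,z)$, and
\begin{equation}\label{Aw}
A\in c^0+S^{9/4},\qquad w\in Y^{1,1/4}.
\end{equation}
By \eqref{incl}, $\psi\in Y^{0,-1}$ and $\psi-Q_{c^0}\in Y^{9/4,-1}$. For
$e\in\CC$ we have
\begin{equation}\label{dQ}
\partial_cQ_c[e]=\frac e{\Sigma_c}
-\frac{2\tau^4|c|^2\operatorname{Re}(\bar ce)\,c}{3\Sigma_c^3},
\qquad \partial_r(rQ_c)=\frac{\tau^4|c|^4c}{3\Sigma_c^3}.
\end{equation}
Using $\Delta=r^{-1}\partial_r^2r$, the equation of $Q_c$ and the chain rule, we
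find
\begin{equation}\label{RQ}
\cR(Q_A)=\frac{iA_\tau+A_{rr}}{\Sigma_{c^0}}+\frac{\tau^3}{\sigma^3}\Phi_0
+\frac{\tau^4}{\sigma^3}\Big(\Phi_1\big[A_\tau,A_{rr},\tfrac1rA_r\big]
+\Phi_2[A_r,A_r]\Big).
\end{equation}
Here $\Phi_1$ is linear, $\Phi_2$ is bilinear, and $\Phi_0,\Phi_1,\Phi_2$ depend
smoothly on $A$ near $c^0$ and on $\tau^4/\sigma^2\in[0,1]$. In particular
$\cR(Q_{c^0})\in Y^{6,-3}\subset Y^{1,-7/4}$.

\textbf{Step 2.} Improving the error. Suppose that \eqref{Aw} holds and that
$G=\cR(\psi)\in Y^{m,-7/4}$ for an integer $m\ge1$. We claim that there are
$B\in S^{m+5/4}$ and $\phi\in Y^{m,1/4}$ such that
\begin{equation}\label{gain}
\cR(Q_{A+B}+w+\phi)\in Y^{m+9/4,-7/4}\subset Y^{m+2,-7/4}.
\end{equation}
Take $\phi$ from Lemma~\ref{inner}, and let $G_\infty=(i\pt+\mathcal L)\phi+G$.
Then
\[
\cR(\psi+\phi)-G_\infty=\tau^4\big(f(\psi+\phi)-f(\psi)-f'(Q_{c^0})\phi\big),
\]
which belongs to
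$Y^{0,2}\,Y^{0,-3}\,Y^{9/4,-1}\,Y^{m,1/4}\subset Y^{m+9/4,-7/4}$.

Next, $\Sigma_{c^0}G_\infty\in Y_\infty^{m,-3/4}\subset S^{m-3/4}$.
Lemma~\ref{outer} gives $B\in S^{m+5/4}$ with
$iB_\tau+B_{rr}=-\Sigma_{c^0}G_\infty$. With $\tilde w=w+\phi$, write
\[
\cR(Q_A+\tilde w)=\cR(Q_A)+(i\pt+\Delta)\tilde w
+\tau^4\big(f(Q_A+\tilde w)-f(Q_A)\big),
\]
and replace $A$ by $A+B$. The first term of \eqref{RQ} changes by $-G_\infty$.
The other terms of \eqref{RQ} change by elements of $Y^{m+29/4,-3}$. The last
term above changes by an element of
\[
Y^{8,0}\,Y^{0,-3}\,Y^{1,1/4}\,Y^{m+5/4,-1}\subset Y^{m+29/4,-3}.
\]
Since $Y^{m+29/4,-3}\subset Y^{m+9/4,-7/4}$ by \eqref{incl}, this proves
\eqref{gain}.

Start from $(A,w)=(c^0,0)$, iterate with $m=1,3,5,\dots$, and take Borel sums of
the corrections. We obtain $(A,w)$ satisfying \eqref{Aw} and such that
$\cR(Q_A+w)\in Y^{m,-3}$ for every $m$. As $\sigma\gtrsim\rho^4$, this error is
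\emph{flat}: it is smooth up to $\tau=0$ and vanishes to infinite order at
$(\tau,z)=(0,0)$.

\textbf{Step 3.} Truncation. Let $\psi_0=\chi_{\delta/2}(Q_A+w)$. Its error is
still flat. If $\cR(\psi_n)=\tau^nG_n(z)+O(\tau^{n+1})$ is flat, put
\[
\psi_{n+1}=\psi_n+\frac{i\tau^{n+1}}{n+1}G_n .
\]
The function $G_n$ is radial, supported in $\overline{B_\delta}$, and vanishes to
infinite order at $z=0$. Hence $\cR(\psi_{n+1})$ is flat and $O(\tau^{n+1})$. Let
$\Psi$ be $\psi_0$ plus a Borel sum in $\tau$ of these corrections. Then
$\Psi-\psi_0$ and $\cR(\Psi)$ are flat, and the Taylor series of $\cR(\Psi)$ on
$\{\tau=0\}$ is zero. This proves (i).

Set $c(\tau)=A(\tau,0)$. From \eqref{Aw} and $\nabla A(\tau,0)=0$ we get
\[
|A-c|+\tau|\pt(A-c)|+r|\nabla A|\lesssim r^2\rho^{1/4},\qquad
|\pt\Psi|\lesssim\tau^3\sigma^{-3}+\sigma^{-1}.
\]
These bounds and \eqref{Aw} give (ii) and (iii). Finally
$\Psi^*=\psi_0|_{\tau=0}$, and $(A,w)$ does not depend on $\delta$, so (iv)
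follows by dominated convergence.
\end{proof}

We now assemble the bubbles. Fix
$\Psi_0^*\in C_c^\infty(\R^3\setminus\{v_1,\dots,v_K\})$. Step~3 applied to
$\psi_0=\Psi_0^*$ gives a function $\Psi_0(\tau,y)$, smooth up to $\tau=0$ and
supported in $\operatorname{supp}\Psi_0^*$, with $\Psi_0(0)=\Psi_0^*$ and
$\cR(\Psi_0)=O(\tau^\infty)$. Take $\delta$ so small that the balls
$v_k+B_{5\delta}$ are disjoint from each other and from
$\operatorname{supp}\Psi_0^*$. Let $(c_k,\Psi_k)$ be given by
Proposition~\ref{app} with $c^0=c_k^0$, and set
\[
U=\Psi_0+\sum_{k=1}^K\cG_k\Psi_k,\qquad V=\tau^4f'(U),\qquad H=-\Delta-V .
\]
From now on $\tau$ is small, and in particular $2|b_k|\tau<\delta$. The summands
of $U$ have disjoint supports, so
\begin{equation}\label{RU}
\|\cR(U)\|_{H^s}=O(\tau^\infty)\qquad\text{for every }s .
\end{equation}
Constants may depend on $U$.

\subsection{Decomposition around $K$ solitary waves}
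Choose a smooth real vector field $b$, supported in
$\bigcup_k(v_k+B_{5\delta})$ and equal to $b_k$ on $v_k+B_{4\delta}$. Put
$D=\nabla-ib$ and $\theta=\chi_\delta$.

To work \emph{in the frame $k$} means to replace each function $h$ by
$\cG_k^{-1}h$, restricted to $B_{3\delta}$, and to drop the index $k$. In this
frame $D$ becomes $\nabla$, $U$ becomes the radial function $\Psi$, and
$i\pt-H$ keeps its form with $V=\tau^4f'(\Psi)$. With $c=c(\tau)$ and
$\lambda\simeq\tau^2$ as in \eqref{Qc}, define
\begin{gather*}
V_c=\tau^4f'(Q_c),\qquad H_c=-\Delta-V_c,\qquad P=V-V_c,\\
Z[e]=\partial_cQ_c[e],\qquad
Y^\pm=\frac c{|c|}\lambda^{-1/2}\cY^\pm\Big(\frac z\lambda\Big).
\end{gather*}
The $Z[e]$, $e\in\CC$, span the rescaled phase and scaling modes, and
\[
H_cZ[e]=0,\qquad -iH_cY^\pm=\pm e_0\lambda^{-2}Y^\pm .
\]
Time derivatives include the dependence through $c(\tau)$, with $e$ held fixed.
Proposition~\ref{app}, \eqref{dQ} and $\tau\rho\lesssim\sigma^{3/4}$ give, for
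$|e|\le1$,
\begin{equation}\label{pw}
\begin{gathered}
|V_c|+\tau|\pt V_c|\lesssim\tau^4\sigma^{-4},\qquad
|P|+\tau|\pt P|\lesssim\tau^3\sigma^{-2},\\
|\partial_z^\alpha Z|\lesssim\sigma^{-1-|\alpha|},\qquad
|\partial_z^\alpha\pt^jZ|\lesssim\tau^{4-j}\sigma^{-3-|\alpha|}\quad(j=1,2),\\
|H(\theta Z)|\lesssim\tau^3\sigma^{-3}+\mathbf 1_{\{\delta\le r\le2\delta\}} .
\end{gathered}
\end{equation}

For $\lambda\le R\le\sqrt\tau$, \eqref{dQ} also gives
\begin{equation}\label{Om}
\Omega_R(e',e):=\ip{Z[e']}{i\chi_RZ[e]}
=\operatorname{Im}(e'\bar e)\int\frac{\chi_R}{\Sigma_c^2}+O(\tau^2|e||e'|),
\end{equation}
and the integral is comparable to $R$. Fix $M$ so large that
Lemma~\ref{spec}(ii) holds, and that $\Omega_R$ is invertible with
$|\Omega_R^{-1}|\lesssim R^{-1}$ whenever $R\ge M\lambda$.

\begin{lemma}\label{dec}
Every $\eps\in H^1$ can be written uniquely as
\[
\eps=\sum_k\cG_k(p_k\cdot\nabla\Psi_k)+\xi,\qquad
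\xi=\sum_k\cG_k(\theta Z_k[a_k])+\eta,
\]
with $p_k\in\R^3$, $a_k\in\CC$ and, in each frame,
\begin{equation}\label{orth}
\ip\eta{\chi_\lambda\partial_jQ_c}=0\quad(j=1,2,3),\qquad
\ip\eta{i\chi_{M\lambda}Z[e]}=0\quad(e\in\CC).
\end{equation}
\end{lemma}

\begin{proof}
The conditions decouple in $k$ because of the supports. They decouple between
$p$ and $a$ by parity, since $Z$ is even in $z$ and $\nabla\Psi$ is odd. The
matrix for $a$ is $\Omega_{M\lambda}$. The matrix for $p$ is
$\ip{\partial_l\Psi}{\chi_\lambda\partial_jQ_c}$, a multiple of the identity
which is comparable to $\tau^{-2}$ by Proposition~\ref{app}(iii).
\end{proof}

The size of $\eps$ and its exponential directions are measured by
\[
N=\nt{D\eta}+\tau^{-1/4}\sum_k|a_k|+\sum_k|p_k|,\qquad
\beta_k^\pm=\ip\xi{\theta H_cY^\mp}\quad\text{(in the frame $k$)}.
\]
By parity, $\xi$ may be replaced by $\eps$ in the definition of $\beta_k^\pm$.
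The diamagnetic, Hardy and Sobolev inequalities give
$\|\eta\|_{L^6}+\|\eta/\sigma\|_{L^2(B_{3\delta})}\lesssim\nt{D\eta}$. Thus, for
$g$ supported in $\overline{B_{2\delta}}$,
\begin{equation}\label{hardy}
|\ip\eta g|\lesssim\nt{\sigma g}\nt{D\eta}.
\end{equation}
Since $\int\sigma^{-4}\simeq\tau^{-2}$, we deduce for such $g$ that
\begin{equation}\label{star}
|g|\lesssim\sigma^{-3}\quad\Longrightarrow\quad
|\ip\eta g|\lesssim\tau^{-1}N,\qquad
|\ip{Z[a]}g|+|\ip\xi g|\lesssim\tau^{-7/4}N .
\end{equation}

\section{Backward Uniform Estimates}\label{s3}

We solve the linearized equation for increasing $\tau$, that is, backward in $t$:
\begin{equation}\label{lin}
i\pt\eps=H\eps+F\quad\text{on }[\tau_1,\tau_0],\qquad
\eps(\tau_1)=\sum_k\alpha_k\,\cG_k(\theta Y_k^+)(\tau_1),\quad\alpha\in\R^K .
\end{equation}

\begin{proposition}\label{unif}
There are $L$ and $n_0$ such that, for every $n\ge n_0$, there are $\tau_*(n)>0$
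and $C_n$ with the following property. Let $0<\tau_1<\tau_0\le\tau_*(n)$ and
$F\in C([\tau_1,\tau_0];H^2)$. Every solution of \eqref{lin} satisfies
\begin{equation}\label{est}
\sup_{[\tau_1,\tau_0]}\tau^{-n}\|\eps\|_{H^2}\le C_n\Big(
\sup_{[\tau_1,\tau_0]}\tau^{-n-L}\|F\|_{H^2}
+\tau_0^{-n-L}|\beta^+(\tau_0)|\Big).
\end{equation}
Moreover, there is exactly one $\alpha$ for which $\beta^+(\tau_0)=0$.
\end{proposition}

\subsection{Setting}
Decompose a solution of \eqref{lin} as in Lemma~\ref{dec}, and set
\[
\cN=N+\tau^{-5}\|F\|_{H^1}.
\]
In each frame we have
\begin{equation}\label{jac}
(i\pt-H)\nabla\Psi=\nabla\cR(\Psi)=O(\tau^\infty).
\end{equation}
Therefore
\begin{equation}\label{xi}
i\pt\xi=H\xi+\tilde F-i\sum_k\cG_k(\dot p_k\cdot\nabla\Psi_k),\qquad
\|\tilde F\|_{H^1}\lesssim\tau^5\cN .
\end{equation}
The last sum disappears when \eqref{xi} is paired, in a frame, with a radial
function. All the test functions used below have $L^2$ norm $O(\tau^{-2})$, so
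$\tilde F$ contributes $O(\tau^3\cN)$ to such pairings. We will not mention these
two facts again. Up to and including \eqref{close}, implicit constants are
independent of $n$, $\tau_0$ and $\tau_1$.

\subsection{Modulation Equations}

\begin{lemma}\label{mod}
In each frame the following hold.
\begin{enumerate}
\item \emph{Translations.} $|\dot p|\lesssim\tau^{-1}\cN$.
\item \emph{Resonances.} Let $R(\tau)$ be $M\lambda$, $\sqrt\tau$ or a constant,
and consider times at which $M\lambda\le R\le\sqrt\tau$. Define $a_R\in\CC$ by
$\Omega_R(a_R,e)=\ip\xi{i\chi_RZ[e]}$ for all $e$. Then $a_{M\lambda}=a$ and
\[
|a_R-a|\lesssim R^{1/2}\nt{D\eta},\qquad|\dot a_R|\lesssim R^{-3/2}\cN .
\]
\item \emph{Exponential directions.}
$|\dot\beta^\pm\mp e_0\lambda^{-2}\beta^\pm|\lesssim\tau^{-2}\cN$.
\end{enumerate}
\end{lemma}

\begin{proof}
Proof of (i). The function $g=\chi_\lambda\partial_jQ_c$ is odd, so
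$\ip\xi g=0$. Differentiating and using parity,
\[
\ip{\dot p\cdot\nabla\Psi}g=\ip\eta{H(ig)+\pt g}+O(\cN).
\]
The function $H(ig)+\pt g$ is $O(\tau^{-8})$ and is supported in
$r\lesssim\tau^2$. By \eqref{hardy}, the right side is $O(\tau^{-3}\cN)$. The
left side is comparable to $\tau^{-2}\dot p_j$.

Proof of (ii). Let $g=\chi_RZ[e]$ with $|e|=1$. By \eqref{hardy},
$|\ip\eta{ig}|\lesssim R^{3/2}\nt{D\eta}$, which gives the first estimate. In
particular $|a_R|\lesssim\tau^{1/4}N$. Next,
\[
\frac d{d\tau}\ip\xi{ig}=-\ip\xi{H_cg}+\ip\xi{Pg+i\chi_R\pt Z}
+\ip\xi{iZ\,\pt\chi_R}+O(\cN).
\]
Since $H_cZ[a]=0$, the first pairing equals $\ip\eta{H_cg}$. Here
$H_cg=-[\Delta,\chi_R]Z$ is $O(R^{-3})$ and is supported in $r\simeq R$, so this
pairing is $O(R^{-1/2}N)$. The second is $O(\tau^{5/4}N)$ by \eqref{pw} and
\eqref{star}. As $|\dot R|\lesssim R/\tau$ and $R\le\sqrt\tau$, the third is
bounded by
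\[
\tau^{-1}\big(R^{3/2}N+R|a|\big)\lesssim R^{-1/2}N .
\]
Finally $|\frac d{d\tau}\Omega_R|\lesssim R/\tau$. Hence
$|\dot a_R|\lesssim R^{-3/2}\cN+\tau^{-1}|a_R|\lesssim R^{-3/2}\cN$.

Proof of (iii). Let $g=\theta H_cY^\mp$. Since $\cY^\mp$ is Schwartz,
\[
H_c(ig)=\pm e_0\lambda^{-2}g+O(\tau^\infty),\qquad
|P(ig)|+|\pt g|\lesssim\sigma^{-3}.
\]
Now $\dot\beta^\pm=\ip\xi{H_c(ig)-P(ig)+\pt g}+O(\cN)$, and \eqref{star}
applies.
\end{proof}

For $I=[s,s']\subset[\tau_1,\tau_0]$ with $s'\le2s$, write $\cN_I=\sup_I\cN$.
Lemma~\ref{mod}(ii) implies that, on $I$,
\begin{equation}\label{holder}
|\dot a|\lesssim s^{-3}\cN_I,\qquad
|a(\tau)-a(\tau')|\lesssim|\tau-\tau'|^{1/4}\cN_I .
\end{equation}
Indeed, the first bound is the case $R=M\lambda$. It implies the second when
$|\tau-\tau'|\le Cs^4$. Otherwise, for $C$ large, we can use the constant radius
$R=|\tau-\tau'|^{1/2}$, for which
$R^{1/2}+R^{-3/2}|\tau-\tau'|=2|\tau-\tau'|^{1/4}$.

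These two bounds will be used through the next lemma.

\begin{lemma}\label{young}
Let $h>0$, and let $g_1,g_2$ be real $C^1$ functions on $I=[s,s']$ such that
$|\dot g_j|\le h^{-3/4}$ and $|g_j(\tau)-g_j(\tau')|\le|\tau-\tau'|^{1/4}$. Then
\[
\Big|\int_I(g_1-g_1(s))\,\dot g_2\,d\tau\Big|\lesssim|I|\,h^{-1/2}.
\]
\end{lemma}

\begin{proof}
Call the integral $J(I)$. If $|I|\le h$, then
$|J(I)|\le|I|^2h^{-3/2}\le|I|h^{-1/2}$. If $I'$ and $I''$ are the left and right
halves of $I$, then $J(I)-J(I')-J(I'')$ is the increment of $g_1$ on $I'$ times
the increment of $g_2$ on $I''$. It is thus at most $|I|^{1/2}$ in modulus.
Bisect until the length is at most $h$. The generation of intervals of length
$l>h$ contributes at most $|I|\,l^{-1/2}$, and the sum over the generations is
$O(|I|h^{-1/2})$.
\end{proof}

\subsection{Energy estimates}
Consider the functional
\[
\cE=\nt{D\xi}^2-\ip{V\xi}\xi=\ip{(H+\cB)\xi}\xi,\qquad
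\cB=2ib\cdot\nabla+i\operatorname{div}b+|b|^2 .
\]

\begin{lemma}\label{energy}
\begin{enumerate}
\item \emph{Coercivity.} There is a constant $C$ such that
\[
C^{-1}\nt{D\eta}^2\le\cE+C\big(|\beta^+|^2+|\beta^-|^2+\tau^{1/4}N^2\big).
\]
\item \emph{Time variation.} For $I=[s,s']\subset[\tau_1,\tau_0]$ with $s'\le2s$,
\[
|\cE(s')-\cE(s)|\lesssim\Big(\frac{|I|}s+s^{3/2}\Big)\cN_I^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Proof of (i). By \eqref{pw} and \eqref{hardy}, in each frame
\[
|\ip{H(\theta Z[a])}{2\eta+\theta Z[a]}|\lesssim|a|(N+|a|)\lesssim\tau^{1/4}N^2 .
\]
So we may replace $\xi$ by $\eta$ in $\cE$. The part of $V$ coming from $\Psi_0$
contributes $O(\tau^4N^2)$.

In each frame, Hardy's inequality and the pigeonhole principle give
$R\in[\tau,\sqrt\tau]$ such that
$\|\eta/\sigma\|^2_{L^2(R\le r\le2R)}\lesssim|\log\tau|^{-1}\nt{D\eta}^2$. For
$h=\chi_R\eta$ we then have, as $\tau\to0$,
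\[
\nt{\nabla h}^2\le\|\nabla\eta\|_{L^2(B_\delta)}^2+o(1)\nt{D\eta}^2,\qquad
\ip{V\eta}\eta=\ip{V_ch}h+o(1)\nt{D\eta}^2 .
\]
The function $h$ satisfies \eqref{orth}. Also
$\ip h{H_cY^\mp}=\beta^\pm+O(\tau^\infty)N$, because $\ip Z{H_cY^\mp}=0$ and
$\cY^\mp$ is Schwartz. After rescaling, Lemma~\ref{spec}(ii) gives
\[
\ip{V_ch}h\le(1-\kappa)\nt{\nabla h}^2+C\big(|\beta^+|^2+|\beta^-|^2\big)
+O(\tau^\infty)N^2 .
\]
Summing over the $K$ disjoint balls proves (i).

\smallskip
Proof of (ii). \textbf{Step 1.} We claim that
\begin{equation}\label{dE1}
\dot\cE=-\sum_k\ip{(\pt V)\xi}\xi_k+O(\tau^{-1}\cN^2),
\end{equation}
where the $k$th term, including the time derivative, is computed in the frame
$k$. By \eqref{xi},
\begin{align*}
\dot\cE={}&\big[-\ip{(\pt V)\xi}\xi+2\ip{\cB\xi}{iV\xi}\big]
+2\ip{\cB\xi}{i\Delta\xi}\\
&-2\ip{(H+\cB)\xi}{i\tilde F}-2\sum_k\ip{H\xi}{\dot p\cdot\nabla\Psi}_k .
\end{align*}
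Where $b=b_k$ we have $\pt(\cG_kh)=\cG_k\pt h+i\cB\cG_kh$. Hence the bracket
equals the main term of \eqref{dE1}, up to $O(N^2)$ coming from $\Psi_0$.

The next term is the quadratic form of the commutator of $\Delta$ and $\cB$. This
is a second order operator with coefficients supported in
$\operatorname{supp}\nabla b$, a compact set near which $\xi=\eta$. So this term
is $O(N^2)$. The term with $\tilde F$ is $O(\cN^2)$, because
$\nt{D\xi}\lesssim\tau^{-3/4}N$ and $|V|\lesssim\sigma^{-2}$ in each frame.

Finally, parity, \eqref{jac} and Proposition~\ref{app}(ii) give
\[
|\ip{H\xi}{\partial_j\Psi}|=|\ip\eta{H\partial_j\Psi}|
\lesssim\nt{D\eta}\big(\nt{\pt\Psi}+1\big)\lesssim N .
\]
Together with Lemma~\ref{mod}(i), this proves \eqref{dE1}.

\textbf{Step 2.} The resonant term. Fix a frame. Since $\theta=1$ on the support
of $V$,
\[
\ip{(\pt V)\xi}\xi=\ip{(\pt V)\eta}\eta
+\ip{\theta(\pt V_c+\pt P)Z[a]}{2\xi-Z[a]} .
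\]
The first term is $O(\tau^{-1}N^2)$ by \eqref{pw} and Hardy's inequality. The
term with $\pt P$ is $O(N^2)$ by \eqref{star}.

Differentiating $H_cZ[e]=0$ gives $(\pt V_c)Z[e]=H_c\pt Z[e]$. On $\R^3$ this
function is orthogonal to every $Z[e']$, and it is $O(\tau^3r^{-5}|e|)$ for
$r\ge\delta$. Hence $\ip{\theta(\pt V_c)Z[a]}{Z[a]}=O(N^2)$. Moreover, with
$\zeta[e]=\theta\,\pt Z[e]$,
\[
\theta(\pt V_c)Z[e]=H\zeta[e]+O(\tau^2\sigma^{-3}|e|).
\]
Using \eqref{star} once more, we obtain
\[
\ip{(\pt V)\xi}\xi=2\ip{H\xi}{\zeta[a]}+O(\tau^{-1}N^2).
\]

Write $a=a^1+ia^2$, $\zeta_1=\zeta[1]$, $\zeta_2=\zeta[i]$, and define
$q_j=\ip{i\xi}{\zeta_j}$. Since $|\pt\zeta_j|\lesssim\tau^2\sigma^{-3}$,
\eqref{xi} and \eqref{star} give
\begin{equation}\label{dq}
\dot q_j=\ip{H\xi}{\zeta_j}+O(\cN).
\end{equation}
Restoring the index $k$, we have shown that
\begin{equation}\label{dE2}
\dot\cE=-2\sum_{k=1}^K\sum_{j=1}^2a_k^j\,\dot q_{k,j}+O(\tau^{-1}\cN^2).
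\end{equation}

\textbf{Step 3.} Regularity of $q_j$. We claim that, on $I$,
\begin{equation}\label{holderq}
|\dot q_j|\lesssim s^{-2}\cN_I,\qquad
|q_j(\tau)-q_j(\tau')|\lesssim s\,|\tau-\tau'|^{1/4}\cN_I .
\end{equation}
By \eqref{pw}, $|H\zeta_j|\lesssim\tau^{-1}\sigma^{-3}$ and
$|\ip{H(\theta Z[a])}{\zeta_j}|\lesssim|a|$. So the first bound follows from
\eqref{dq} and the estimate for $\eta$ in \eqref{star}. It implies the second
when $|\tau-\tau'|\le s^4$.

For the remaining case, write
\[
q_j=\ip{i\eta}{\zeta_j}+m_j(\tau)[a],\qquad
m_j(\tau)[e]=\ip{i\theta Z[e]}{\zeta_j}.
\]
We have $|\ip{i\eta}{\zeta_j}|\lesssim\tau^2N$, $|m_j|\lesssim\tau$ and
$|\dot m_j|\lesssim1$. By \eqref{holder},
\[
|q_j(\tau)-q_j(\tau')|\lesssim
\big(s^2+s|\tau-\tau'|^{1/4}+s^{1/4}|\tau-\tau'|\big)\cN_I .
\]
This proves \eqref{holderq} for $s^4\le|\tau-\tau'|\le s$.

\textbf{Step 4.} Conclusion. By \eqref{holder} and \eqref{holderq},
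Lemma~\ref{young} applies with $h=s^4$ to fixed multiples of $a^j/\cN_I$ and
$q_j/(s\cN_I)$. Therefore
\[
\Big|\int_Ia^j\dot q_j\,d\tau\Big|\lesssim\frac{|I|}s\,\cN_I^2
+|a(s)|\,|q_j(s')-q_j(s)|\lesssim\Big(\frac{|I|}s+s^{3/2}\Big)\cN_I^2 .
\]
Integrating \eqref{dE2} over $I$ gives (ii).
\end{proof}

\subsection{Closing the Estimates}
\begin{proof}[Proof of Proposition~\ref{unif}]
Let $n\ge1$, and assume that $n\tau_0^3$ is small. Put
\[
X=\sup_{[\tau_1,\tau_0]}\tau^{-n}\cN,\qquad
X_0=\tau_0^{-n}|\beta^+(\tau_0)|+\tau_0^2X .
\]

\emph{Estimate on $\beta^\pm$ and on the data.} By Lemma~\ref{mod}(iii),
\[
\frac d{d\tau}(\tau^{-n}\beta^\pm)
=\Big(\pm\frac{e_0}{\lambda^2}-\frac n\tau\Big)\tau^{-n}\beta^\pm+O(\tau^{-2}X),
\]
and the coefficient is comparable to $\pm\tau^{-4}$. Integrating from $\tau_0$
gives $|\beta^+|\lesssim\tau^nX_0$. At $\tau_1$ we have
$\beta_k^+=\alpha_k(\ip{\cY^+}{\cH\cY^-}+O(\tau_1^\infty))$, so
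\[
|\alpha|\lesssim|\beta^+(\tau_1)|\lesssim\tau_1^nX_0 .
\]
At that time $p=0$ by parity, $|a|\lesssim\tau_1|\alpha|$ by \eqref{Om}, and
$\nt{D\xi}+\nt{D\eta}\lesssim|\alpha|$. Hence
\[
N(\tau_1)+|\beta^-(\tau_1)|+|\cE(\tau_1)|^{1/2}\lesssim\tau_1^nX_0 .
\]
Integrating from $\tau_1$ now gives $|\beta^-|\lesssim\tau^nX_0$.

\emph{Estimate on $\eta$.} Divide $[\tau_1,\tau]$ at the points
$\tau(1+1/n)^{-j}$ and apply Lemma~\ref{energy}(ii) on each piece. Since
$\sum_{j\ge0}(1+1/n)^{-2nj}\le4/3$,
\[
|\cE(\tau)|\lesssim\tau^{2n}\big(X_0^2+(n^{-1}+\tau_0^{3/2})X^2\big).
\]
By Lemma~\ref{energy}(i),
$\nt{D\eta}\lesssim\tau^n\big(X_0+(n^{-1/2}+\tau_0^{1/8})X\big)$.

\emph{Estimate on $p$ and $a$.} Integrating parts (i) and (ii) of
Lemma~\ref{mod} from $\tau_1$, with $R=\sqrt\tau$, we get
\[
|p|+\tau^{-1/4}|a_{\sqrt\tau}|\lesssim\tau^n(X_0+n^{-1}X).
\]
Also $\tau^{-1/4}|a-a_{\sqrt\tau}|\lesssim\nt{D\eta}$. Altogether,
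\begin{equation}\label{close}
X\lesssim(n^{-1/2}+\tau_0^{1/8})X+\tau_0^{-n}|\beta^+(\tau_0)|
+\sup\tau^{-n-5}\|F\|_{H^1}.
\end{equation}
For $n$ large and then $\tau_0$ small, the first term on the right is absorbed.

\emph{Sobolev norms.} The decomposition gives $\nt{D\eps}\lesssim\tau^{-3}N$.
Since $V$ has compact support and $|V|\lesssim\tau^{-4}$, we have
$\frac d{d\tau}\nt\eps\lesssim\tau^{-4}\nt{D\eps}+\nt F$. Hence
$\|\eps\|_{H^1}\lesssim\tau^{n-6}X$.

Let $l\ge2$, and let $\varphi$ be a spatial derivative of $\eps$ of order $l-1$.
Then $i\pt\varphi=H\varphi+F_l$, where
$\|F_l\|_{H^1}\lesssim\tau^{-C_l}\|\eps\|_{H^{l-1}}+\|F\|_{H^l}$. We have
\[
\frac d{d\tau}\ip{H\varphi}\varphi
=-\ip{(\pt V)\varphi}\varphi-2\ip{H\varphi}{iF_l};
\]
for $l=2$ this is justified by approximating $F$ with smooth functions.
Therefore, whenever $F\in C([\tau_1,\tau_0];H^l)$,
\begin{multline}\label{high}
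\|\eps(\tau)\|_{H^l}^2\lesssim\tau_1^{-4}\|\eps(\tau_1)\|_{H^l}^2
+\tau^{-4}\|\eps(\tau)\|_{H^{l-1}}^2\\
+\int_{\tau_1}^\tau s^{-C_l}\big(\|\eps\|_{H^{l-1}}+\|F\|_{H^l}\big)
\|\eps\|_{H^l}\,ds .
\end{multline}
Here $\|\eps(\tau_1)\|_{H^l}\lesssim\tau_1^{-2l}|\alpha|$. The case $l=2$ and
Gronwall's lemma give $\|\eps\|_{H^2}\lesssim\tau^{n-C}X$, with $C$ independent
of $n$. Replacing $n$ by $n+C$, we obtain \eqref{est} with $L=C+5$.

Finally, $\alpha\mapsto\beta^+(\tau_0)$ is an affine map from $\R^K$ to itself.
Its linear part is injective, by \eqref{est} with $F=0$. So it vanishes at
exactly one point.
\end{proof}

\section{Compactness Argument}\label{s4}

\subsection{Construction of a sequence of backward solutions}
The function $\psi=U+\eps$ solves \eqref{conf} if and only if
$i\pt\eps=H\eps+F(\eps)$, where
\[
F(\eps)=-\cR(U)-\tau^4\big(f(U+\eps)-f(U)-f'(U)\eps\big).
\]
Each derivative of $U$ is bounded by a power of $\tau^{-1}$. Thus, for
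$\eps,\eps'$ in the unit ball of $H^2$ and $l\ge2$,
\begin{equation}\label{nl}
\begin{aligned}
\|F(\eps)-F(\eps')\|_{H^2}&\lesssim\tau^{-L'}
\big(\|\eps\|_{H^2}+\|\eps'\|_{H^2}\big)\|\eps-\eps'\|_{H^2},\\
\|F(\eps)-F(0)\|_{H^l}&\lesssim\tau^{-C_l}\|\eps\|_{H^2}\|\eps\|_{H^l},
\end{aligned}
\end{equation}
for some fixed $L'$.

\begin{proposition}\label{exact}
There are $\tau_0>0$ and a solution $\psi=U+\eps\in C((0,\tau_0];\mathcal S)$ of
\eqref{conf} such that every Schwartz seminorm of $\eps(\tau)$ is
$O(\tau^\infty)$.
\end{proposition}

\begin{proof}
Fix $n\ge n_0$ with $n>L+L'$. To $\eps\in C([\tau_1,\tau_0];H^2)$ associate the
solution of \eqref{lin} with source $F(\eps)$ and $\beta^+(\tau_0)=0$. By
\eqref{RU}, \eqref{est} and \eqref{nl}, this map is a contraction of the unit
ball for the norm $\sup\tau^{-n}\|\eps\|_{H^2}$, provided $\tau_0$ is small. The
choice of $\tau_0$ does not depend on $\tau_1$. Let $\eps_{\tau_1}$ be the fixed
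point. Its value at $\tau_1$ is smooth and compactly supported, so it is Schwartz
on $[\tau_1,\tau_0]$ by persistence of regularity and decay. All the bounds below
are uniform in $\tau_1$.

Suppose that $\|\eps_{\tau_1}\|_{H^2}\lesssim\tau^m$ for some $m\ge n$. Then
$\|F(\eps_{\tau_1})\|_{H^2}\lesssim\tau^{2m-L'}$. Put $m'=2m-L-L'$ and
$\tau'=\min(\tau_0,\tau_*(m'))$. If $\tau_1<\tau'$, apply \eqref{est} with
exponent $m'$ on $[\tau_1,\tau']$, where $\beta^+(\tau')$ is bounded. This gives
$\|\eps_{\tau_1}\|_{H^2}\lesssim\tau^{m'}$, a bound which is trivial for
$\tau\ge\tau'$. Iterating, we find $\|\eps_{\tau_1}\|_{H^2}=O(\tau^\infty)$.

In particular $|\alpha|\lesssim|\beta^+(\tau_1)|=O(\tau_1^\infty)$. By
\eqref{high}, \eqref{nl}, Gronwall's lemma and induction on $l$, we get
$\|\eps_{\tau_1}\|_{H^l}=O(\tau^\infty)$ for every $l$.

For the weights, let
$\mu_{m,l}=\sum_{|\nu|\le l}\nt{\langle y\rangle^m\partial^\nu\eps_{\tau_1}}$.
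The terms of the equation that contain $U$ are supported in a fixed compact set.
Hence
\[
\dot\mu_{m,l}\lesssim\mu_{m-1,l+1}
+\|\eps_{\tau_1}\|_{W^{l,\infty}}^4\,\mu_{m,l}+O(\tau^\infty),
\]
and $\mu_{m,l}=O(\tau^\infty)$ by induction on $m$.

The equation bounds the time derivatives as well. By Ascoli's theorem, along a
sequence $\tau_1\to0$ the functions $\eps_{\tau_1}$ converge in $\mathcal S$,
locally uniformly on $(0,\tau_0]$. The limit has the required properties.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
For $\psi^*$ with $\langle y\rangle\psi^*\in L^2$, define $u_+$ by
\[
e^{it\Delta}u_+=\cT(e^{i\tau\Delta}\psi^*),\qquad\text{that is,}\qquad
\overline{\psi^*(y)}=(2i)^{-3/2}\,\hat u_+(y/2).
\]
The map $\psi^*\mapsto u_+$ is an isomorphism from $\langle y\rangle^{-1}L^2$
onto $H^1$. By density, we can choose
$\Psi_0^*\in C_c^\infty(\R^3\setminus\{v_1,\dots,v_K\})$ whose image lies in
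$\mathcal O$. Proposition~\ref{app}(iv) gives $\nt{\Psi_k^*}\le C\delta^{1/2}$.
So, for $\delta$ small, the image $u_+$ of
\[
\psi^*=\Psi_0^*+\sum_k\Psi_k^*(\cdot-v_k)
\]
also lies in $\mathcal O$. With these choices, let $\psi$ be given by
Proposition~\ref{exact}, and set $u=\cT\psi$ and $T_0=1/\tau_0$. Then $u$ is a
Schwartz solution of \eqref{nls} on $[T_0,\infty)$.

Propositions~\ref{app} and~\ref{exact} show that, as $\tau\to0$,
\begin{equation}\label{lim}
\nt{\langle y\rangle(\psi-\psi^*)}
+\Big\|\tau\nabla\psi-\sum_k\cG_k(\tau\nabla Q_{c_k^0})\Big\|_{L^2}
\longrightarrow0 .
\end{equation}
Since $e^{i\tau\Delta}\psi^*\to\psi^*$ in $L^2$, this proves the $L^2$ part of
\eqref{conv}.

For the gradient, we use the identities
\[
\nabla\cT=\cT\big(\tau\nabla-\tfrac i2y\big),\qquad
\big(\tau\nabla-\tfrac i2y\big)e^{i\tau\Delta}=-\tfrac i2e^{i\tau\Delta}y .
\]
Together with \eqref{lim}, they yield
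\begin{align*}
\nabla(u-e^{it\Delta}u_+)
&=\cT\Big(\tau\nabla\psi-\tfrac i2\big(y\psi-e^{i\tau\Delta}(y\psi^*)\big)\Big)\\
&=\sum_k\cT\cG_k(\tau\nabla Q_{c_k^0})+o_{L^2}(1).
\end{align*}
In \eqref{back}, $\nabla W_k$ is concentrated at the scale $|X|\simeq1/t$, where
the exponential factor tends to $1$. After rescaling, dominated convergence shows
that the $k$th summand is $\nabla W_k+o_{L^2}(1)$. This proves \eqref{conv}.\qed

\end{document}
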